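\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\V}{\mathbf V}
\newcommand{\B}{\mathbf B}
\newcommand{\qn}{\mathfrak q(n)}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fX}{\mathfrak X}
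\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\OG}{\mathrm{OG}}
\newcommand{\LG}{\mathrm{LG}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\bna}{\begin{enumerate}[{\rm(a)}]}
\newcommand{\bni}{\begin{enumerate}[{\rm(i)}]}
\newcommand{\ee}{\end{enumerate}}

\title[Queer Gaudin Model and Crystal Bases]
{The Queer Gaudin Model, Crystal Bases\\ and Schubert Calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a Gaudin model for the queer Lie superalgebra $\qn$. Its
eigenspaces give every irreducible polynomial $\qn$-module a canonical
decomposition indexed by its crystal, and the even and odd Kashiwara
operators arise from degenerations of this decomposition. The same model
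indexes the summands of tensor products by the points of Schubert
intersections in the orthogonal Grassmannian.
\end{abstract}

\maketitle

\section{Introduction}

A crystal basis lives at $q=0$, and one wants to know whether it comes from
an actual basis of the module. For Lie algebras the global bases of Kashiwara
and Lusztig give one answer. A second answer comes from the Gaudin model.
Halacheva, Kamnitzer, Rybnikov and Weekes \cite{HKRW} showed that the
eigenlines of the shift of argument algebra in an irreducible module form its
crystal. The Kashiwara operators record how these lines degenerate on the
walls of the Weyl chamber. In type $A$, Mukhin, Tarasov and Varchenko
\cite{MTV1,MTV2} identified the spectrum of the Gaudin model with
intersections of Schubert varieties. This explains why the
Littlewood--Richardson coefficients govern both tensor products and the
cohomology of Grassmannians.

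Crystal bases for the queer Lie superalgebra $\qn$ were introduced by
Grantcharov, Jung, Kang, Kashiwara and Kim \cite{GJKKK1,GJKKK2}. They have two
unusual features. An element $b$ of the crystal stands for a vector space
$l_b$ rather than a line, and the basic odd Kashiwara operators are attached
to only one node of the Dynkin diagram. Neither of the answers above carries
over directly. Already for $n=1$ the crystal lattice is spanned by $v$ and
$q^{\la-1}k_{\overline1}v$, whereas the evident bar involution fixes $v$ and
$k_{\overline1}v$. Moreover, $\qn$ has no nondegenerate even invariant form,
so the usual Gaudin Hamiltonians are not defined. The work on Gaudin models
for Lie superalgebras, such as \cite{MVY,Lu,CL}, concerns algebras which do
have such a form.

In this paper we construct a Gaudin model for $\qn$ and use it to lift the
crystal bases of \cite{GJKKK1} to the classical modules. The model is built
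from {\it odd} operators $H_1,\dots,H_N$ on the tensor power $\V^{\otimes N}$
of the natural representation. They depend on points $x_1,\dots,x_N$ and on a
vector $a\in\C^n$. They satisfy Clifford relations, so their squares commute.
By letting the points coincide we obtain a commutative algebra $\cA(a)$ acting
on each irreducible polynomial module $V(\la)$. Our main theorem
(Theorem~\ref{th:main}) states that, for $0<a_1<\dots<a_n$, the joint
eigenspaces of $\cA(a)$ are canonically indexed by the crystal:
$$V(\la)=\bigoplus_{b\in B(\la)}l_b(a).$$
Every $l_b(a)$ has the dimension of the highest weight space. On the wall
$a_p=a_{p+1}$ the spaces $l_b(a)$ merge exactly along the $p$-strings, and on
the face $a_1=a_2=0$ they merge exactly along the $\mathfrak q(2)$-components.
These degenerations determine all Kashiwara operators. The parameter $a$
ranges over a chamber of type $B$, and odd symmetries appear only where $a$
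has zero entries. This accounts for the single odd node. The tensor product
rule of \cite{GJKKK1} is recovered in the same way
(Theorem~\ref{th:crystal}).

For $a=0$ the model links $\qn$ to Schubert calculus. By the theorems of
Sergeev \cite{Ser1} and Pragacz \cite{Pra}, Schur $P$-functions describe both
the characters of $\qn$ and the Schubert classes of the maximal orthogonal
Grassmannian. We give a direct reason for this. Any product
$V(\la^1)\otimes\dots\otimes V(\la^r)$ splits into submodules indexed by the
points of the corresponding Schubert intersections
(Theorem~\ref{th:schubert}). We also express the spinor coordinates of these
points as eigenvalues of explicit operators. This is the orthogonal
counterpart of the formula of Karp and Purbhoo \cite{KP}. The geometry of
these intersections was studied by Purbhoo \cite{Pur}, by reduction to type
$A$.

Several ideas below are borrowed. The use of walls to define crystal operators
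comes from \cite{HKRW}. The identification of a commutative algebra with the
functions on a Schubert cell follows the strategy of \cite{MTV2}, and our
determinant is modelled on those of \cite{Wil,MTV3}. Our Hamiltonians are
related to the Dunkl operators of Khongsap and Wang \cite{KW}. The matrix
$L(z)$ below is, up to normalization, a rational form of the matrix found by
Rudneva and Zabrodin \cite{RZ} for the poles of BKP solutions, and
\eqref{eq:BKP} is the BKP condition of \cite{DJKM}. We do not construct global
bases at generic $q$. For $a\ne0$, we prove simplicity of the spectrum for
$\V^{\otimes N}$ and for the irreducible modules, but not for general tensor
products.

\section{The queer superalgebra}

Let $\Cl_N$ be the superalgebra with odd generators $\ka_1,\dots,\ka_N$ and
relations $\{\ka_i,\ka_j\}=2\delta_{ij}$, where braces denote the
anticommutator. Put $\V=\C^n\otimes\Cl_1$, so that
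$$\V^{\otimes N}=(\C^n)^{\otimes N}\otimes\Cl_N .$$
For an $n\times n$ matrix $X$, let $X^{(i)}$ denote its action on the $i$-th
copy of $\C^n$, and let $\ka_i$ act by left multiplication. Then $\qn$ acts by
the even operators $\sum_iX^{(i)}$ and the odd operators
$\sum_iX^{(i)}\ka_i$. The group $S_N$ permutes the copies of $\C^n$ and the
$\ka_i$ simultaneously. Set $c_i(v)=(-1)^{|v|}v\ka_i$. We use the Hermitian
product for which the tensor products of basis words with monomials in the
$\ka_i$ are orthonormal. We write $e_{pp'}$ for the matrix units and
$\V_p\subset\V$ for the $p$-th weight space.

Let $\pi_{ij}$ exchange the $i$-th and $j$-th copies of $\C^n$ and act
trivially on $\Cl_N$. Define odd Hermitian operators
$$t_{ij}=\pi_{ij}(\ka_i-\ka_j),\qquad J_N=\sum_{k<N}t_{Nk}.$$

Characters are polynomials in $\xi_1,\dots,\xi_n$. For a strict partition
$\la$, let $P_\la$ be the Schur $P$-polynomial, let $g_\la$ be the number of
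standard shifted tableaux of shape $\la$, and put
$d_\la=2^{\lceil\ell(\la)/2\rceil}$. The $k$-th box in a row of a shifted
diagram has {\it content} $k-1$. We recall the following facts.

\begin{prop}\label{prop:known}\hfill
\bna
\item {\rm\cite{Ser1}} The module $\V^{\otimes N}$ is completely reducible.
The image of $U(\qn)$ and the algebra generated by $S_N$ and the $c_i$ are
supercommutants of each other. Up to parity, the irreducible summands are the
modules $V(\la)$ with $|\la|=N$ and $\ell(\la)\le n$, and
$\ch V(\la)=d_\la P_\la$.
\item {\rm\cite{Naz,Ser2}} Let $M\subset\V^{\otimes(N-1)}$ be isotypic of type
$\mu$. On the $\la$-isotypic part of $M\otimes\V$, the operator $J_N^2$ acts
by $c(c+1)$, where $c$ is the content of the box $\la/\mu$.
\item {\rm\cite{GJKKK1,GJKKK2,GJKKK3}} Let $\B=\{1,\dots,n\}$ be the crystal
of $\V$. The connected components of $\B^{\otimes N}$ are copies of the
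crystals $B(\la)$. The crystal $B(\la)$ has character $P_\la$ and a unique
highest weight vector.
\ee
\end{prop}

We use the tensor product rule of \cite{GJKKK1}. Thus $1\otimes2$ is a
$1$-string by itself, and $\tilde f_{\overline1}$ acts on the rightmost letter
belonging to $\{1,2\}$.

Set
$$\fc=\{a\in\R^n\,;\,0<a_1<\dots<a_n\},\qquad
\fX=\{x\in\R^N\,;\,x_1>\dots>x_N\}.$$
For $a\in\overline\fc$ put $I_\al=\{p\,;\,a_p=\al\}$ and
$\fl_a=\mathfrak q(I_0)\oplus\bigoplus_{\al>0}\gl(I_\al)\subset\qn$. A
{\it type} $\La=(\nu,(\eta^\al)_{\al>0})$ consists of a strict partition $\nu$
and partitions $\eta^\al$. Put
$$\chi_\La=P_\nu(\xi_p\,;\,p\in I_0)\prod_{\al>0}
s_{\eta^\al}(\xi_p\,;\,p\in I_\al).$$
The nonzero $\chi_\La$ are linearly independent, and each of them contains a
monomial with coefficient $1$. The character of an irreducible $\fl_a$-summand
of $\V^{\otimes N}$ is a multiple of one of them. By the Pieri rules
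\cite{Mac}, $P_1\chi_\La=\sum\chi_{\La'}$, where $\La'$ runs over the types
obtained from $\La$ by adding one box.

These data depend only on the relatively open face $F$ of $\overline\fc$ which
contains $a$. An {\it $F$-component} of a crystal is a connected component for
the operators $\tilde f_p$ with $a_p=a_{p+1}$, together with
$\tilde f_{\overline1}$ if $a_2=0$. By the tensor product rule and
Proposition~\ref{prop:known}(c), every $F$-component of $\B^{\otimes N}$ has
character $\chi_\La$ for some $\La$.

We will use two lemmas on limits. In the first, $U$ is a convex subset of a
real vector space and $U\subset U'\subset\overline U$.

\begin{lemma}\label{lem:cont}\hfill
\bna
\item Let $\theta$ be a continuous vector-valued function on $U$. If at each
point of $U'$ it is locally bounded and has finitely many limit values, then
it extends continuously to $U'$.
\item Consider a continuous family, over $U'$, of tuples of commuting
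Hermitian operators, and suppose that the number of joint eigenspaces is
constant on $U$. Then over $U$ the joint eigenspaces $l_b$ and eigenvalues
$\theta_b$ can be numbered so that they vary continuously. Each $\theta_b$
extends continuously to $U'$. The joint eigenspace at $y\in U'$ with
eigenvalue $\theta$ is the limit of the sum of the $l_b$ with
$\theta_b(y)=\theta$.
\ee
\end{lemma}

\begin{proof}
By convexity the set of limit values at a point is connected, which gives (a).
Part (b) follows from (a), the continuity of spectral projections and the
simple connectivity of $U$.
\end{proof}

\begin{lemma}\label{lem:compress}
Let $\Theta_k$ be Hermitian operators and let $Z_k$ be $\Theta_k$-stable
subspaces converging to $Z$. Suppose that $Z\subset U$, where $U$ is a
subspace on which $\Theta_k$ converges to a linear map $\Theta$. Let
$\Theta_U$ be $\Theta$ followed by the orthogonal projection to $U$. Then
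$\Theta_U$ preserves $Z$, and $\Theta_k|_{Z_k}$ converges to $\Theta_U|_Z$.
\end{lemma}

\begin{proof}
Let $v_k\in Z_k$ converge to $v$. For $v'\in U$ we have
$$\langle\Theta_kv_k,v'\rangle=\langle v_k,\Theta_kv'\rangle
\longrightarrow\langle v,\Theta v'\rangle=\langle\Theta_Uv,v'\rangle .$$
Since $\Theta_kv_k\in Z_k$, taking $v'\in Z$ shows that $\Theta_kv_k$
converges to a vector of $Z$. The formula identifies this vector with
$\Theta_Uv$.
\end{proof}

\section{The Gaudin Hamiltonians}

Let $a\in\C^n$ and $A_i=\operatorname{diag}(a_1,\dots,a_n)^{(i)}$. Write
$x_{ij}=x_i-x_j$.

\begin{definition}
For distinct $x_1,\dots,x_N\in\C$, the {\em odd Gaudin Hamiltonians} are
$$H_i=A_i\ka_i+\sum_{j\ne i}\frac{t_{ij}}{x_{ij}}\qquad(i=1,\dots,N).$$
\end{definition}

For distinct indices, direct multiplication gives
\begin{equation}\label{eq:t}
\begin{gathered}
t_{ji}=-t_{ij},\qquad t_{ij}^2=2,\qquad \{t_{ij},t_{kl}\}=0,\qquad
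t_{ij}t_{jk}=t_{jk}t_{ki}=t_{ki}t_{ij},\\
t_{ij}X^{(i)}\ka_i=-X^{(j)}\ka_jt_{ij},\qquad \{t_{ij},X^{(k)}\ka_k\}=0 .
\end{gathered}
\end{equation}
Hence the $t_{ij}$ supercommute with $\qn$. The $H_i$ preserve weights and
anticommute with the $c_j$. For $a\in\overline\fc$ they supercommute with
$\fl_a$, and for real $x$ and $a$ they are Hermitian. Moreover,
\begin{equation}\label{eq:clifford}
\{H_i,H_j\}=4/x_{ij}^2\qquad(i\ne j).
\end{equation}
Indeed, the terms involving $a$ cancel by the second line of \eqref{eq:t}. The
terms with a third index $k$ add up to $\{t_{ij},t_{jk}\}$ times
$\frac1{x_{ij}x_{jk}}+\frac1{x_{jk}x_{ki}}+\frac1{x_{ki}x_{ij}}=0$.
It follows from \eqref{eq:clifford} that $H_i^2$ commutes with every $H_j$.

Define an $N\times N$ matrix $L(z)$ with commuting entries by
$$L_{ii}=z^2-H_i^2,\qquad L_{ij}=\frac{2z}{x_{ij}}-\frac2{x_{ij}^2}
\quad(i\ne j).$$
Thus $-L(0)$ is the Gram matrix $\bigl(\frac12\{H_i,H_j\}\bigr)$. Put
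$$y_i=\frac1{u-x_i},\qquad w(u)=\prod_i(u-x_i),\qquad
f(z)=\prod_i(z^2-A_i^2).$$
With $y=(y_i)$ and $\mathbf 1=(1,\dots,1)^T$ as column vectors, set
$$\Phi(u,z)=\det\begin{pmatrix}L(z)&2z\mathbf 1\\ y^T&1\end{pmatrix}.$$
Let $K=\Phi(u,\partial)$, where $\partial=d/du$ and the coefficients are
written on the left. We denote formal adjoints by $*$.

\begin{prop}\label{prop:Phi}\hfill
\bna
\item The function $w\Phi$ is a polynomial in $u,z,x,a$.
\item We have $\det L=f(z)$, and
\begin{align*}
\Phi&=f(z)-f'(z)u^{-1}+O(u^{-2})&&(u\to\infty),\\
\Phi&=z^{2N}-2(w'/w)z^{2N-1}+O(z^{2N-2})&&(z\to\infty).
\end{align*}
\item For distinct $x_i$, the Laurent expansion
$\sum_{k\ge-1}\varphi_k(u-x_i)^k$ of $\varphi=e^{uz}\Phi$ satisfies
\begin{equation}\label{eq:pole}
2\varphi_1=H_i^2\varphi_{-1}.
\end{equation}
\item For all $x$ we have
\begin{equation}\label{eq:BKP}
K^*\partial K=f(\partial)\,\partial\,f(\partial).
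\end{equation}
\ee
\end{prop}

\begin{proof}
(a) Since $\Phi$ is affine in $y$, the only possible poles of $w\Phi$ lie on
the hyperplanes $x_i=x_j$. Let $\varepsilon=x_{12}\to0$ at a generic point of
$x_1=x_2$. Replace the first two rows by their sum and their difference, and
do the same for the first two columns. With $H_\pm=H_1\pm H_2$ and
$G=\frac12\{H_+,H_-\}$, the upper left block becomes
$$\begin{pmatrix}2z^2-H_+^2&-4z/\varepsilon-G\\
4z/\varepsilon-G&2z^2-H_-^2\end{pmatrix}.$$
Here $H_-$ is regular, $H_+=2t_{12}/\varepsilon+O(1)$, and
$H_+^2=H_-^2+8/\varepsilon^2$. So the determinant of the block is
$$4z^4-4z^2H_-^2-\tfrac14[H_+,H_-]^2 .$$
This is regular, because \eqref{eq:t} shows that $t_{12}$ commutes with $H_-$
at $\varepsilon=0$. The entries of the block have poles of order at most
$2,1,1,0$. Outside the block, the entries of the second row and the second
column are $O(\varepsilon)$, and all other entries are regular. Hence the
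terms of the determinant which use at most one entry of the block are regular
too.

(b) By (a), the coefficients of the expansion of $\Phi$ at $u=\infty$ are
polynomial in $x$. The first two are $\det L$ and
$-2z\mathbf 1^T\operatorname{adj}(L)\mathbf 1$. If we replace $x$ by $sx$ and
let $s\to\infty$, then $L$ tends to $\operatorname{diag}(z^2-A_i^2)$, and the
two coefficients tend to $f$ and $-f'$. So they do not depend on $x$. Finally,
\begin{equation}\label{eq:gamma}
\Phi=f(z)\Bigl(1+\sum_j\gamma_jy_j\Bigr),\qquad\text{where }
L\gamma=-2z\mathbf 1 .
\end{equation}
Since $\gamma_j=-2/z+O(z^{-2})$, this gives the expansion in $z$.

(c) By \eqref{eq:gamma}, after removing the factor $e^{x_iz}f(z)$ we have
$\varphi_{-1}=\gamma_i$ and
$$2\varphi_1=z^2\gamma_i+2z+\sum_{j\ne i}
\Bigl(\frac{2z}{x_{ij}}-\frac2{x_{ij}^2}\Bigr)\gamma_j .$$
Thus \eqref{eq:pole} is the $i$-th equation of $L\gamma=-2z\mathbf 1$.

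(d) By (a) we may assume that the $x_i$ are distinct. The jets of the
functions $e^{uz}$ at $x_i$ span all jets. So $K\varphi$ has at most a simple
pole and satisfies \eqref{eq:pole} for every $\varphi$ holomorphic at $x_i$.
For two such functions $\vartheta$ and $\varphi$, the residue of
$\vartheta\,K^*\partial K\varphi$ at $x_i$ equals
$$\operatorname{Res}\,(K\vartheta)(K\varphi)'
=(K\vartheta)_{-1}(K\varphi)_1-(K\vartheta)_1(K\varphi)_{-1}=0 .$$
Hence the coefficients of $K^*\partial K$ have no finite poles. By (b), they
tend to those of $f(\partial)\partial f(\partial)$ as $u\to\infty$.
\end{proof}

\begin{definition}
For any $x\in\C^N$, the {\em Bethe algebra} $\cB(x,a)$ is the commutative
algebra generated by the coefficients of $w\Phi$ as a polynomial in $u$ and
$z$. We put $\cA(a)=\cB(0,a)$.
\end{definition}

For distinct $x_i$, the algebra $\cB(x,a)$ is generated by
$H_1^2,\dots,H_N^2$. Indeed, $\varphi_{-1}$ is invertible in \eqref{eq:pole}
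for large $z$. The coefficients of $w\Phi$ are even, commute with the $c_i$,
and are Hermitian for real $x$ and $a$. They are invariant under the
simultaneous action of $S_N$ on $\V^{\otimes N}$ and on $x$. By
Proposition~\ref{prop:known}(a), $\cA(a)$ therefore lies in the image of
$U(\qn)$, and it acts on every $V(\la)$ with $|\la|=N$.

\section{Simple spectrum}

We recall the concomitant of a differential operator $\cD$. It is the pairing
defined by $\vartheta\cD\varphi-\varphi\cD^*\vartheta=[\vartheta,\varphi]'$.
It is a perfect pairing of $\ker\cD^*$ with $\ker\cD$. It is symmetric if
$\cD^*=-\cD$ and skew if $\cD^*=\cD$. If $\cD=\cD_1\cD_2$, then $\ker\cD_1^*$
is orthogonal to $\ker\cD_2$.

Fix $a\in\overline\fc$ and a polynomial
$f=\prod_{\al\ge0}(z^2-\al^2)^{N_\al}$. Let $\cW\subset\V^{\otimes N}$ be the
sum of the weight spaces on which $\prod_i(z^2-A_i^2)$ takes this value. The
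space $\cQ=\ker f(\partial)\partial f(\partial)$ has dimension $4N+1$ and
carries a nondegenerate symmetric form, for which $\partial$ is skew. It is
the direct sum of the generalized eigenspaces $\cQ_\zeta$ of $\partial$, and
$\cQ_\zeta$ consists of polynomials multiplied by $e^{\zeta u}$. The form
pairs $\cQ_\zeta$ with $\cQ_{-\zeta}$ and makes their degree flags dual.

A $\partial$-graded maximal isotropic subspace $E=\bigoplus_\zeta E_\zeta$ is
determined by $E_0$ and the $E_\al$ with $\al>0$, since $E_{-\al}$ is the
annihilator of $E_\al$. Here graded means that $E_\zeta\subset\cQ_\zeta$. Such
subspaces form a variety $\mathcal G$. It is a union of products of the
orthogonal Grassmannian of $\cQ_0$ with Grassmannians of the $\cQ_\al$. The
degree flags divide $\mathcal G$ into Schubert cells.

Let $|E_\zeta|$ be the sum of the degrees occurring in $E_\zeta$ minus
$\binom{\dim E_\zeta}2$. The polynomial part of the Wronskian $\Wr(E)$ has
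degree $\sum_\zeta|E_\zeta|$. We have $|E_{-\al}|=|E_\al|$, and the orthogonal
cell of $E_0$ has dimension $|E_0|/2$. Hence
\begin{equation}\label{eq:celldim}
\text{the cell containing $E$ has dimension }\tfrac12\deg\Wr(E).
\end{equation}
We always normalize Wronskians to be monic.

Let $R\subset\operatorname{End}(\cW)\otimes\C[x]$ be generated by the
coefficients of $w\Phi$. It contains $\cS=\C[x]^{S_N}$, and it acts on
$\cM=(\cW\otimes\C[x])^{S_N}$.

\begin{prop}\label{prop:cells}
The map $K\mapsto\ker K$ identifies $\Spec R$ with a disjoint union of
$N$-dimensional Schubert cells of $\mathcal G$, and $\Wr(\ker K)=w^2$. The
ring $R$ is finite and flat over $\cS$, and $\cM$ is a faithful projective
$R$-module. For distinct $x_i$, the image of $\cB(x,a)$ in
$\operatorname{End}(\cW)$ is $R/\mathfrak m_xR$, where
$\mathfrak m_x\subset\cS$ is the ideal of $x$.
\end{prop}

\begin{proof}
The $\cS$-module $\cM$ is finite and projective, and
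$\cM/\mathfrak m_x\cM=\cW$ for distinct $x_i$. So $R$ acts faithfully on
$\cM$, and it is finite and torsion-free over $\cS$. It is reduced, because
its elements are normal operators for real $x$.

A point of $\Spec R$ gives a scalar monic operator $K$ of order $2N$. By
\eqref{eq:BKP}, its kernel $E$ is an isotropic subspace of $\cQ$. It is graded
because $K$ has rational coefficients. By Proposition~\ref{prop:Phi}(b),
$\Wr(E)=w^2$. Since $R$ is reduced and $wK$ has constant rank on $\cQ$, we
obtain a morphism $\Spec R\to\mathcal G$. By \eqref{eq:celldim}, its image
lies in the union of the $N$-dimensional cells. Each of these cells $X$ is
open and closed in the union. Thus $R=\prod_XR_X$, and we have homomorphisms
$\C[X]\to R_X$.

The coefficients of $w^2K$ are regular functions of $E\in X$, by the Wronskian
formula for the operator with kernel $E$. As $w$ is monic, the coefficients of
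$w$ and of $wK$ are polynomials in them. So $\C[X]\to R_X$ is surjective. If
$R_X\ne0$, then $R_X$ has dimension $N$. Since $\C[X]$ is a domain of
dimension $N$, we get $\C[X]\simeq R_X$.

Thus $R$ is regular, and it is flat over $\cS$. The module $\cM$ is
Cohen--Macaulay of depth $N$, so it is projective over $R$ by the
Auslander--Buchsbaum formula. Being faithful, it has positive rank on every
cell of $\Spec R$. Hence $R/\mathfrak m_xR$ acts faithfully on
$\cM/\mathfrak m_x\cM$.
\end{proof}

\begin{theorem}\label{th:simple}
Let $x\in\fX$ and $a\in\overline\fc$. Every joint eigenspace of $\cB(x,a)$ in
$\V^{\otimes N}$ is an $\fl_a$-module with character $2^N\chi_\La$ for some
type $\La$.
\end{theorem}

\begin{proof}
For $x\in\fX$ the algebra $\cB(x,a)$ is semisimple. By
Proposition~\ref{prop:cells}, its dimension does not depend on $x$. So the
eigenspaces vary continuously with $x$, and their characters are constant.

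We claim that the weight multiplicities of an eigenspace are divisible by
$2^N$. Suppose first that $a_1>0$. Then $\det L(0)=f(0)\ne0$. So on each weight
space of an eigenspace, the $H_i$ and the $c_i$ satisfy the relations of a
nondegenerate Clifford algebra with $2N$ generators. This is a matrix algebra
of size $2^N$, and the claim follows. In general, an eigenspace for $a$ is a
limit of sums of eigenspaces for $a+\varepsilon(1,\dots,1)$.

We now argue by induction on $N$. Fix $x_1,\dots,x_{N-1}$ and let
$x_N\to-\infty$. Then $H_N\to A_N\ka_N$, and the other $H_j$ tend to the
Hamiltonians on $N-1$ factors. Along a subsequence, a given eigenspace
converges to an $\fl_a$-module
$$Z\subset M\otimes\V_{I_\al},\qquad \V_{I_\al}=\bigoplus_{p\in I_\al}\V_p ,$$
where $M$ is an eigenspace on $N-1$ factors. By induction
$\ch M=2^{N-1}\chi_\La$. So the isotypic components of $M\otimes\V_{I_\al}$
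have characters $2^N\chi_{\La'}$, where $\La'$ is obtained by adding a box to
the partition attached to $\al$. It suffices to show that $Z$ lies in one of
these components, for then the divisibility forces equality.

Put $U=\V^{\otimes(N-1)}\otimes\V_{I_\al}$. If $\al>0$, we apply
Lemma~\ref{lem:compress} to $x_N(H_N^2-\al^2)$, which converges on $U$ to
$\{A_N\ka_N,J_N\}$. We have
$$\{A_N\ka_N,t_{Nk}\}=\pi_{Nk}\bigl(A_N+A_k+(A_N-A_k)\ka_N\ka_k\bigr).$$
Therefore the compression of the limit to $U$ is $2\al\,\Omega_\al$, where
$$\Omega_\al=\sum_{k<N}\ \sum_{p,p'\in I_\al}e^{(k)}_{pp'}e^{(N)}_{p'p}.$$
This is the Jucys--Murphy operator of $\gl(I_\al)$. It acts on the component
of type $\La'$ by the usual content $c$ of the added box, and distinct boxes
have distinct contents. So $Z$ lies in one component. We record that the
eigenvalue $h_N$ of $H_N^2$ satisfies
\begin{equation}\label{eq:content}
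x_N(h_N-\al^2)\longrightarrow2\al c .
\end{equation}

If $\al=0$, we apply Lemma~\ref{lem:compress} to $x_NH_N$, which converges on
$U$ to $J_N$. The compression of $J_N$ to $U$ is the analogous operator for
$\mathfrak q(I_0)$, acting on the positions which carry letters from $I_0$.
Its square is scalar on $Z$. By Proposition~\ref{prop:known}(b), $Z$ again
lies in one component.
\end{proof}

\section{Crystal bases}

By Theorem~\ref{th:simple}, the number of joint eigenspaces is constant on
$\fX\times F$ for every face $F$. On $\fX\times\fc$ there are $n^N$ of them,
each of dimension $2^N$. If we replace $x$ by $sx$ and let $s\to\infty$, then
$H_i^2\to A_i^2$. By Lemma~\ref{lem:cont}, we can therefore label them as
$$\V^{\otimes N}=\bigoplus_{b\in\B^{\otimes N}}l_b(x,a),$$
where $l_b(x,a)$ is continuous in $(x,a)$ and
$l_b(sx,a)\to\V_{b_1}\otimes\dots\otimes\V_{b_N}$. The eigenvalue $h_j(b)$ of
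$H_j^2$ on $l_b$ extends continuously to $\fX\times\overline\fc$.

We say that $b$ and $b'$ lie in the same {\it $F$-class} if $h_j(b)=h_j(b')$
for all $j$ at a point of $\fX\times F$. This does not depend on the point,
since the number of eigenspaces is constant. The eigenspaces over $F$ are the
limits of the sums of the $l_b$ over the $F$-classes. So every $F$-class has
character $\chi_\La$ for some $\La$. If $F'\subset\overline F$, then every
$F'$-class is a union of $F$-classes.

\begin{theorem}\label{th:crystal}
For every face $F$ of $\overline\fc$, the $F$-classes are the $F$-components
of the crystal $\B^{\otimes N}$.
\end{theorem}

Let $F_p$ be the face on which $a_p=a_{p+1}$ is the only equality. Let
$F_{\overline1}$ be the face $0=a_1=a_2<a_3<\dots<a_n$. The classes for these
faces determine the crystal structure. Indeed, $\tilde f_pb$ is the element of
weight $\wt b-\epsilon_p+\epsilon_{p+1}$ in the $F_p$-class of $b$, if there
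is one. A connected $\mathfrak q(2)$-crystal consists of one string or of two
strings of different lengths. So it has no nontrivial automorphisms as a
$\gl(2)$-crystal, and its odd arrows are determined by its even ones.

\begin{proof}
{\it Step 1: the $F_p$-classes are the $p$-strings.}
We use induction on $N$. Put $t=-1/x_N$ and fix $x_1,\dots,x_{N-1}$. The
operators $H_j^2$ are continuous at $t=0$. The eigenvalue attached to
$b\otimes p'$ tends to $\bigl((h_j(b))_{j<N},a_{p'}^2\bigr)$ as $t\to0$. For
$a\in\fc$ this is clear when the $x_j$ are far apart, and it follows in
general from Lemma~\ref{lem:cont}.

Hence every $F_p$-class lies either in $C\otimes p'$ with $p'\ne p,p+1$, or in
$C\otimes\{p,p+1\}$, where $C$ is a $p$-string of $\B^{\otimes(N-1)}$. By
characters, $C\otimes p'$ is a single class. Likewise $C\otimes\{p,p+1\}$
consists of a long class with $|C|+1$ elements and a short class with $|C|-1$
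elements. The two extreme weights belong to the long class. Each other weight
occurs for exactly two elements, $b=s\otimes p$ and $b'=s'\otimes(p+1)$. By
the tensor product rule, we must show that $b$ lies in the long class.

Start from a point of $F_p$ with $a_p=a_{p+1}=\al$, and change $a_{p+1}$ to
$\al+\delta$. We claim that $h_N(b)\ne h_N(b')$ for all small positive
$\delta$ and $t$. Suppose that equality holds along a sequence
$(\delta,t)\to0$. We may assume that $\delta/(\delta+t)\to\tau\in[0,1]$. The
space $l_b\oplus l_{b'}$ converges to a weight space $Z$ of
$M\otimes(\V_p\oplus\V_{p+1})$, where $M$ is the eigenspace attached to $C$.
Lemma~\ref{lem:compress}, applied to $(H_N^2-\al^2)/(\delta+t)$, shows that
$$\tau\,e^{(N)}_{p+1,p+1}-(1-\tau)\,\Omega_\al$$
is scalar on $Z$. This is impossible. The space $Z$ is the sum of two nonzero
pieces, distinguished by the last letter. The first operator separates these
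pieces, and $\Omega_\al$ has a nonzero matrix block between them. This proves
the claim.

For fixed $\delta>0$ and $t\to0$ we have $h_N(b)\to\al^2$ and
$h_N(b')\to(\al+\delta)^2$. So the claim gives $h_N(b)\le h_N(b')$ at
$\delta=0$, for all small $t$. The long class comes from adding a box to the
first row, which has the larger content. Since $x_N<0$, formula
\eqref{eq:content} shows that the long class has the strictly smaller value of
$h_N$. Therefore it contains $b$.

\smallskip
{\it Step 2: removing the large letters.}
We show that two words lie in the same $F_{\overline1}$-class if and only if
the following two conditions hold. They have the same letters $\ge3$ in the
same positions, and their subwords in $\{1,2\}$ lie in the same class of the
model with $n=2$ and $a=0$.

Choose the $x_j$ so far apart that $\sum_{k\ne j}\|t_{jk}\|/|x_{jk}|<1/10$ for
all $j$. Take
$$a=(a_1,a_2,3\rho,4\rho,\dots,n\rho),\qquad 0\le a_1\le a_2\le1\le\rho .$$
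Then $\sqrt{h_j(b)}$ is always within $1/10$ of some $a_p$. By continuity it
is within $1/10$ of $a_{b_j}$ if $b_j\ge3$, and also if $(a_1,a_2)=(1/2,1)$.
If $b_j\le2$, then it is less than $2$. In particular, the class of $b$
determines the letters $\ge3$ of $b$ and their positions.

Let $S$ be the set of the remaining positions. Let $U$ be the sum of the
spaces $\V_{b'_1}\otimes\dots\otimes\V_{b'_N}$ over all words $b'$ which agree
with $b$ outside $S$ and have letters $1,2$ in $S$. As $\rho\to\infty$, all
limits of $l_b$ lie in $U$, because $H_j-A_j\ka_j$ is bounded. For $j\in S$,
the restriction of $H_j$ to $U$ does not depend on $\rho$. Its compression to
$U$ is the Hamiltonian of the model with $n=2$ on the positions $S$.

By Lemma~\ref{lem:compress}, all limit values of $(h_j(b))_{j\in S}$ at
$\rho=\infty$ are joint eigenvalues of this smaller model. By
Lemma~\ref{lem:cont}(a), the function $(h_j(b))_{j\in S}$ extends continuously
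to $\rho=\infty$. There it is the eigenvalue labelled by $b|_S$: this holds at
$(a_1,a_2)=(1/2,1)$, and so it holds everywhere by continuity. Taking
$a_1=a_2=0$ proves the ``only if'' part. The converse follows, because the set
of words described by the two conditions has character $\chi_\La$ for a single
$\La$.

\smallskip
{\it Step 3: the face $a=0$.}
The span of the words in a subalphabet is stable under the $H_i$, and the
labels are compatible with restriction to it. So we may enlarge $n$ and assume
that $n\ge N\ge2$. Consider the words which are permutations of $1,\dots,N$.
Let $\sim$ be the equivalence relation on them generated by lying in the same
$\gl(n)$-component and by exchanging the letters $1$ and $2$. On inverse
permutations, $\sim$ is generated by the Knuth relations and the exchange of
the first two entries. By the theorem of Sagan and Worley \cite{Sag,Wor}, its
classes correspond to the standard shifted tableaux with $N$ boxes. So there
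are $\sum_\nu g_\nu$ of them.

Both the classes for $a=0$ and the components of the crystal are unions of
$\gl(n)$-components. For the classes this follows from Step 1. Both are stable
under the exchange of $1$ and $2$ in a permutation. For the classes this
follows from Step 2 and the identity $P_1^2=P_2$. Since
$P_1^N=\sum_\nu g_\nu P_\nu$, both partitions have $\sum_\nu g_\nu$ parts.
Every $\gl(n)$-component contains a permutation. Hence both partitions induce
$\sim$ on permutations, and they coincide.

Restrict to words in $\{1,2\}$. A part with character $P_\nu$ restricts to a
set with character $P_\nu(\xi_1,\xi_2)$. This set is empty or a single
$\mathfrak q(2)$-component. So the theorem holds for $n=2$ and $a=0$, and by
Step 2 it holds for $F_{\overline1}$.

\smallskip
{\it Step 4.} Let $F$ be any face. By the cases $F_p$ and $F_{\overline1}$,
every $F$-class is a union of $F$-components. Its character is a single
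$\chi_\La$, so it is a single component.
\end{proof}

\section{Schubert calculus}

In this section $a=0$. Fix $m\ge N$, and let $\Pol_{2m}$ be the space of
polynomials of degree at most $2m$. It carries the symmetric form
$\sum_k(-1)^k\vartheta^{(k)}\varphi^{(2m-k)}$. Let $\OG$ be the variety of its
$m$-dimensional isotropic subspaces. For a strict partition $\la$ with
$\la_1\le m$, put
$$e_m(\la)=\{m+j\,;\,j\in\la\}\cup\{m-j\,;\,1\le j\le m,\ j\notin\la\}.$$
The subspaces whose set of degrees is $e_m(\nu)$ form a Schubert cell $X^\nu$
of dimension $|\nu|$. The subspaces whose set of vanishing orders at $u_0$ is
$e_m(\la)$ form a cell of codimension $|\la|$. We denote its closure by
$\Omega_\la(u_0)$. The map $E\mapsto\partial^{-1}E$ identifies $X^\nu$ and
these vanishing conditions for $m$ and $m+1$. So the assumption $m\ge N$ is
harmless.

For $S\subset\{1,\dots,N\}$ write $y^S=\prod_{i\in S}y_i$.

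\begin{lemma}\label{lem:indicial}\hfill
\bna
\item We have $z^{-2N}\Phi=\sum_ST_S\,(-z)^{-|S|}y^S$. Here $T_S$ is a
constant operator which acts on the factors in $S$ and does not depend on the
other factors.
\item Put $K_m=\sum_S(-1)^{|S|}T_S\,y^S\partial^{m-|S|}$. At $x=0$ we have
$K_mu^{m+k}=I_N(k)u^k$, and on the $\nu$-isotypic part of $\V^{\otimes N}$,
$$I_N(k)=\prod_{e\in e_m(\nu)}(m+k-e).$$
\ee
\end{lemma}

\begin{proof}
(a) Put $\psi=z^{-2N}\Phi$. By translation invariance, $w\psi$ is a polynomial
in the differences $u-x_i$. As $x_N\to\infty$, the function $\psi$ tends to
the corresponding function for the first $N-1$ factors. The same holds for
every $x_i$. So $\psi$ is affine in each $y_i$, and the coefficient of $y^S$
is the same as in the model on $S$. The powers of $z$ are determined by
homogeneity.

(b) Write $K_m=K'+y_NK''$, where $K'$ is the operator for $N-1$ factors. The
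operators $K'$ and $K''$ do not involve $x_N$. Condition \eqref{eq:pole} holds
at $u=x_N$ for every $x_N$, so
$$\partial^2K''+2\partial K'=\Bigl(\sum_{j<N}t_{Nj}y_j\Bigr)^2K''.$$
Put $x_1=\dots=x_{N-1}=0$ and apply this identity to $u^{m+k}$. Since
$K''u^{m+k}=(I_N-I_{N-1})u^{k+1}$, we obtain
$$\bigl(k(k+1)-J_N^2\bigr)I_N=\bigl(k(k-1)-J_N^2\bigr)I_{N-1}.$$
By Proposition~\ref{prop:known}(b), adding a box of content $c$ multiplies
$I_{N-1}$ by
$$\frac{(k-c-1)(k+c)}{(k-c)(k+c+1)}.$$
The assertion follows by induction from $I_0=(k+1)\cdots(k+m)$.
\end{proof}

By \eqref{eq:BKP} we have $K_m^*\partial K_m=(-1)^m\partial^{2m+1}$. So
Proposition~\ref{prop:cells} applies, with the same proof, to $K_m$ and $\OG$.

The spin module of $\mathfrak{so}(\Pol_{2m})$ has a weight basis $(v_\la)$,
where $v_\la$ is the pure spinor of the subspace spanned by the $u^e$ with
$e\in e_m(\la)$. Write the pure spinor of $E\in\OG$ as
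$s(E)=\sum_\la\Delta_\la(E)v_\la$. The Pl\"ucker coordinate of $E$ attached to
$1,u,\dots,u^{m-1}$ is a constant multiple of $\Delta_\emptyset^2$. Hence
$\Wr(E)$ is proportional to $w_E^2$, where $w_E(u)$ is the coefficient of
$v_\emptyset$ in $e^{u\partial}s(E)$. We scale the $v_\la$ so that
$$w_E(u)=\sum_\la\Delta_\la(E)\,u^{|\la|}.$$
On $X^\nu$ we have $\Delta_\la=0$ unless $\la\subset\nu$, and we normalize
$\Delta_\nu=1$.

\begin{theorem}\label{th:schubert}\hfill
\bna
\item Let $|\nu|=N$ and $\ell(\nu)\le n$. The coefficients of $w\Phi$ on the
$\nu$-isotypic part of $\V^{\otimes N}\otimes\C[x]$ generate an algebra
isomorphic to $\C[X^\nu]$. For distinct $x_i$, the image of $\cB(x,0)$ on the
$\nu$-isotypic part is the coordinate ring of the scheme
$\{E\in X^\nu\,;\,w_E=w\}$.
\item Let $\la^1,\dots,\la^r$ be strict partitions with at most $n$ parts and
total size $N$. Let $u_1,\dots,u_r\in\C$ be distinct, and let $x$ consist of
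the points $u_s$, each repeated $|\la^s|$ times. Then $\cB(x,0)$ acts on
$\bigotimes_sV(\la^s)$, and its generalized eigenspaces give a decomposition
of $\qn$-modules
$$V(\la^1)\otimes\dots\otimes V(\la^r)=\bigoplus_{|\nu|=N}\
\bigoplus_{E\in X^\nu\cap\Omega_{\la^1}(u_1)\cap\dots\cap\Omega_{\la^r}(u_r)}
M_E .$$
If $i(E)$ denotes the intersection multiplicity at $E$, then
$$\ch M_E=d_{\la^1}\cdots d_{\la^r}\,i(E)\,P_\nu .$$
\item For $|S|=|\la|$, let $\Pi^S_\la$ be the projector onto the
$\la$-isotypic part of the factors in $S$. Under the isomorphisms in {\rm(a)},
the spinor coordinate $\Delta_\la$ corresponds to
$$\sum_{|S|=|\la|}\Pi^S_\la\prod_{i\notin S}(-x_i).$$
\ee
\end{theorem}

If the $u_s$ are real, then the $M_E$ are genuine eigenspaces, and $i(E)=1$ by
Purbhoo's theorem \cite{Pur}. Taking characters in (b) shows that products of
$P$-functions compute Schubert intersection numbers. The only rule for
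multiplying Schubert classes used in the proof is the Chevalley formula.

\begin{proof}
(a) The indicial polynomial of $K_m$ at infinity is $I_N$. By
Lemma~\ref{lem:indicial}, the $\nu$-isotypic part is therefore the part
supported on $X^\nu$. Now apply Proposition~\ref{prop:cells}.

(b) Let $S_s$ be the set of indices $i$ with $x_i=u_s$. The algebra $\cB(x,0)$
commutes with the permutations of each $S_s$ and with the $c_i$. So it acts
through $U(\qn)^{\otimes r}$.

At $u_s$, the coefficient of $\partial^{m-k}$ in $K_m$ has a pole of order at
most $k$. Only the subsets of $S_s$ contribute to the term of order $k$. So
the indicial polynomial at $u_s$ is the polynomial of
Lemma~\ref{lem:indicial}(b) for the factors in $S_s$. It follows that the
generalized eigenspace of $E$ lies in the part of $\V^{\otimes N}$ of type
$(\la^1,\dots,\la^r)$ exactly when $E$ has vanishing orders $e_m(\la^s)$ at
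$u_s$ for all $s$. Since $\deg w_E=N$, these $E$ are exactly the points of the
stated intersections.

Let $\operatorname{mult}(E)$ be the length of the scheme $\{w_E=w\}$ at
$E\in X^\nu$. By Theorem~\ref{th:simple}, the eigenspaces on $X^\nu$ have
character $2^NP_\nu$ for real distinct $x_i$. So they do for generic $x$, as
$\cM$ is projective. By flatness and continuity, the generalized eigenspace of
$E$ in $\V^{\otimes N}$ has character $2^N\operatorname{mult}(E)P_\nu$. The
part of type $(\la^1,\dots,\la^r)$ consists, up to parity, of
$2^N\prod_s(g_{\la^s}/d_{\la^s})$ copies of $\bigotimes_sV(\la^s)$. It remains
to prove that
\begin{equation}\label{eq:mult}
\operatorname{mult}(E)=g_{\la^1}\cdots g_{\la^r}\,i(E).
\end{equation}

Let $W_k(u_0)\subset\OG$ be the scheme on which the first $k$ Taylor
coefficients of $w_E$ at $u_0$ vanish. On $\Omega_\mu(0)$, the Taylor
coefficient of order $|\mu|$ at $0$ equals $\Delta_\mu$. By the Chevalley
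formula, its divisor is the sum of the $\Omega_\la(0)$ with $\la/\mu$ a single
box. By induction on $k$ and translation, $W_k(u_0)$ is a complete
intersection of codimension $k$ with cycle
$\sum_{|\la|=k}g_\la[\Omega_\la(u_0)]$. The scheme $\{w_E=w\}$ is the
intersection of the $W_{|\la^s|}(u_s)$ with the smooth variety $X^\nu$. This
gives \eqref{eq:mult}.

(c) Let $\beta_\la(x)$ be the operator on $\V^{\otimes N}$ which corresponds
to $\Delta_\la$. It is polynomial in $x$, homogeneous of degree $N-|\la|$, and
$S_N$-equivariant. It vanishes if $N<|\la|$, and it equals $\Pi_\la$ if
$N=|\la|$.

Let $N>|\la|$. Fix distinct real $x_1,\dots,x_{N-1}$ and let $x_N\to-\infty$.
Along a subsequence, an orthonormal eigenbasis converges to an eigenbasis for
the model on the first $N-1$ factors. The operators $K_m$ converge, so the
corresponding points $E$ converge to the points $E'$ of the smaller model.
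Since $w_E/(-x_N)\to w_{E'}\ne0$, we get $s(E)/(-x_N)\to s(E')$. Therefore
$\beta_\la/(-x_N)$ tends to the operator $\beta_\la$ for $N-1$ factors.

Thus $\beta_\la$ is affine in each $x_i$, and the coefficient of $-x_i$ is
known by induction. As $\beta_\la$ has no constant term, this proves the
formula.
\end{proof}

\section{Existence and uniqueness}

We now come to the irreducible modules. Let $\la$ be a strict partition with
at most $n$ parts, and put $N=|\la|$.

\begin{theorem}\label{th:main}\hfill
\bna
\item For every $a\in\overline\fc$, the algebra $\cA(a)$ acts semisimply on
$V(\la)$. Each joint eigenspace is an $\fl_a$-module with character
$d_\la\chi_\La$ for some type $\La$.
\item There is a unique labelling
$$V(\la)=\bigoplus_{b\in B(\la)}l_b(a)\qquad(a\in\fc)$$
of the joint eigenspaces of $\cA(a)$ with the following properties:
\bni
\item $l_b(a)$ has weight $\wt b$ and dimension $d_\la$, and it depends
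continuously on $a$;
\item for every face $F$ and every $a^0\in F$, the joint eigenspaces of
$\cA(a^0)$ are the limits, as $a\to a^0$, of the spaces
$\bigoplus_{b\in C}l_b(a)$, where $C$ runs over the $F$-components of
$B(\la)$.
\ee
\ee
\end{theorem}

We will prove (a) by counting eigenvalues. The count takes place in a
Lagrangian Grassmannian, which appears when the roles of $u$ and $z$ are
exchanged. We need the following theorem of Mukhin, Tarasov and Varchenko
\cite{MTV1,MTV2}. Consider Schubert varieties in a Grassmannian of spaces of
polynomials, defined by vanishing orders at distinct real points and by
degrees. If their codimensions add up to the dimension of the Grassmannian,
then their intersection is a finite reduced scheme.

Put $\cD=\partial_z^Nz^{-1}\partial_z^N$. It is formally self-adjoint, and its
kernel $\mathcal P$ is spanned by the $z^k$ with $0\le k\le2N$ and $k\ne N$.
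Its concomitant pairs $z^{N+j}$ with $z^{N-j}$. So
$$\omega(\vartheta,\varphi)=[\vartheta(-z),\varphi(z)]$$
is a symplectic form on $\mathcal P$. The degree flag and the flag of
vanishing orders at $0$ are self-dual. At a point $\al\ne0$ the operator $\cD$
is regular, and the concomitant involves derivatives of total order less than
$2N$. So the flags of vanishing orders at $\al$ and at $-\al$ are dual to each
other.

Let $\LG$ be the Lagrangian Grassmannian of $\mathcal P$. Let
$Y^\la\subset\LG$ be the cell of subspaces whose set of degrees is $e_N(\la)$.
It has dimension $N$, and the Wronskians of its points have degree $2N$.

\begin{lemma}\label{lem:dual}
Let $n=N$, $a\in\C^N$ and $f_a=\prod_p(z^2-a_p^2)$. The joint eigenvalues of
$\cA(a)$ on the weight space $V(\la)_{(1,\dots,1)}$ are in bijection with the
points $E\in Y^\la$ such that $\Wr(E)=f_a$.
\end{lemma}

\begin{proof}
Write $f=f_a$. A joint eigenvalue turns $w\Phi|_{x=0}$ into a scalar
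polynomial $\sum q_{jk}u^jz^k$. Put
$$Q=\sum q_{jk}u^j\partial^k=u^NK,\qquad
K^\vee=f(z)^{-1}\sum q_{jk}z^k\partial_z^j .$$
By Proposition~\ref{prop:Phi}(b),
$K^\vee=\partial_z^N-(f'/f)\partial_z^{N-1}+\cdots$. So its kernel $E$ has
Wronskian $f$.

In the skew field of fractions of the Weyl algebra, \eqref{eq:BKP} is
equivalent to
$$Q\,f(\partial)^{-1}\partial^{-1}f(\partial)^{-1}Q^*=u^N\partial^{-1}u^N .$$
Apply the anti-isomorphism $u\mapsto\partial_z$, $\partial\mapsto z$. Let
$\dagger$ be the anti-automorphism with $z\mapsto-z$ and
$\partial_z\mapsto\partial_z$. We obtain
$$(K^\vee)^\dagger z^{-1}K^\vee=\cD .$$
Hence $E\subset\mathcal P$. The adjoint of $(K^\vee)^\dagger z^{-1}$ has kernel
$\{\varphi(-z)\,;\,\varphi\in E\}$, so $E$ is Lagrangian.

The function $\Phi|_{x=0}$ is homogeneous in $(z,a,u^{-1})$. So the indicial
polynomial of $K^\vee$ at infinity does not depend on $a$. For $a=0$,
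Lemma~\ref{lem:indicial}(a) shows that $K^\vee$ is the operator $K_N$ at $x=0$,
written in the variable $z$. By Lemma~\ref{lem:indicial}(b), $E\in Y^\la$.
Conversely, the $q_{jk}$ are regular functions of $E\in Y^\la$. So the map
from eigenvalues to points is injective.

To prove surjectivity, let $\Gamma\subset Y^\la\times\C^N$ be the set of pairs
$(E,a)$ obtained in this way. It is closed, and it projects onto $\C^N$. Its
projection to $Y^\la$ is finite, because $\Wr(E)=f_a$ on $\Gamma$. The image
is therefore closed of dimension $N$, so it is all of $Y^\la$. Thus if
$\Wr(E)=f_a$, then $(E,a')\in\Gamma$ for some $a'$ which differs from $a$ by a
permutation and by signs.

Finally, $\Gamma$ is stable under these changes of $a$. Permutations are
realized by permutation matrices in $GL(N)$. On the weight space of weight
$(1,\dots,1)$ in $\V^{\otimes N}$, the element
$\sum_ie^{(i)}_{pp}\ka_i$ of $\mathfrak q(N)$ has square $1$. It conjugates
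$H_i$ into $-H_i$ with $a_p$ replaced by $-a_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
(a) The generators of $\cA(a)$ are Hermitian and commute with $\fl_a$. Fix
$x\in\fX$, and choose an eigenspace $M$ of $\cB(x,0)$ with character
$2^NP_\la$. Up to parity, it is a sum of $2^N/d_\la$ copies of $V(\la)$. In
particular it is stable under $\cA(a)$.

We have $H_i(\varepsilon x,a)=\varepsilon^{-1}H_i(x,\varepsilon a)$. So as
$\varepsilon\to0$, the eigenspaces of $\cB(\varepsilon x,a)$ cluster into the
eigenspaces of $\cB(x,0)$. Since $w\Phi$ is continuous, they also cluster into
the eigenspaces of $\cA(a)$. Hence each eigenspace of $\cA(a)$ in $M$ is a
limit of sums of eigenspaces of $\cB(\varepsilon x,a)$.

The summands have eigenvalues tending to one point of $\Spec R$, so they
belong to one cell. The weight components of $\cM$ have constant rank on this
cell, so the summands have the same character. By Theorem~\ref{th:simple},
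every eigenspace of $\cA(a)$ in $V(\la)$ therefore has character
$k\,d_\la\chi_\La$ for some integer $k\ge1$. We must prove that $k=1$.

Let $N_\al$ be the size of the partition attached to $\al$ in $\La$. The
integer $k$ does not change if we enlarge the alphabet by repeating values of
$a$, or if we restrict to a subalphabet on which $\chi_\La\ne0$. So we may
assume that $n=N$ and $|I_\al|=N_\al$ for all $\al$.

Call a type {\it admissible} if its partitions have the sizes $N_\al$, and let
$c_\La$ be the coefficient of $\chi_\La$ in $P_\la$. The eigenspaces which meet
the weight space of weight $(1,\dots,1)$ are exactly those of admissible type.
Their integers $k$ add up to $\sum c_\La$, the sum being taken over all
admissible $\La$. By Lemma~\ref{lem:dual}, it suffices to find $\sum c_\La$
distinct points of $Y^\la$ with Wronskian $f_a$.

Let $\La=(\nu,(\eta^\al))$ be admissible. Let $\Sigma_\nu\subset\LG$ be the
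Schubert variety of codimension $|\nu|$ for the flag at $0$. Let
$\Xi_{\eta}(\al)\subset\Gr(N,\mathcal P)$ be the Schubert variety of
codimension $|\eta|$ for the flag at $\al$. Consider the scheme
$$Y_\La=\overline{Y^\la}\cap\Sigma_\nu\cap\bigcap_{\al>0}\Xi_{\eta^\al}(\al).$$
The flags at $\al$ and $-\al$ are dual. So the scheme $\LG\cap\Xi_\eta(\al)$
is contained in the Schubert variety at $-\al$ of the transposed partition.
Thus $Y_\La$ is a closed subscheme of an intersection of Schubert varieties in
$\Gr(N,\Pol_{2N})$. The one at infinity has dimension $2N$. The one at $0$ has
codimension $2N_0$, and those at $\pm\al$ have codimension $N_\al$ each. By
the theorem of Mukhin, Tarasov and Varchenko, $Y_\La$ is finite and reduced.

The Wronskian of a point of $Y_\La$ has degree at most $2N$ and is divisible
by $f_a$. So it equals $f_a$, the point lies in $Y^\la$, and its vanishing
orders determine $\La$. Hence the sets $Y_\La$ are disjoint.

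Since $Y_\La$ is finite and reduced, its cardinality is the intersection
number. By \cite{Pra}, the cohomology ring of $\LG$ is a quotient of the ring
of Schur $Q$-functions, with $[\Sigma_\nu]=Q_\nu$. The class of $\Xi_\eta$
restricts to $S_\eta=\det(Q_{\eta_i-i+j})$. So $|Y_\La|$ is the coefficient of
$Q_\la$ in $Q_\nu\prod_\al S_{\eta^\al}$. We now use the Cauchy identities
\cite[Chapter III]{Mac}
$$\prod_{p,j}\frac{1+\xi_p\zeta_j}{1-\xi_p\zeta_j}
=\sum_\mu P_\mu(\xi)Q_\mu(\zeta)=\sum_\eta s_\eta(\xi)S_\eta(\zeta).$$
Split the variables $\xi_p$ into the groups $I_\al$ and compare the
coefficients of $Q_\la(\zeta)\chi_\La(\xi)$. This gives $|Y_\La|=c_\La$, which
proves (a).

(b) By Theorem~\ref{th:crystal}, the space $M$ chosen above is attached to a
connected component of $\B^{\otimes N}$. We identify this component with
$B(\la)$. For $b\in B(\la)$, let $\theta_b(x,a)$ be the eigenvalue of $w\Phi$
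on $l_b(x,a)$. By Lemma~\ref{lem:cont}, it extends continuously to
$\overline\fX\times\overline\fc$. We have
$$\bigoplus_{b\in B(\la)}l_b(\varepsilon x,a)\longrightarrow M
\qquad(\varepsilon\to0),$$
uniformly for bounded $a\in\fc$. Hence, for $a^0\in\overline\fc$, the
eigenspace of $\cA(a^0)$ in $M$ with eigenvalue $\theta$ has character
$$2^N\sum_{b\,:\ \theta_b(0,a^0)=\theta}\xi^{\wt b}.$$

Let $a^0\in F$. By Theorem~\ref{th:crystal} and continuity, $\theta_b(0,a^0)$
is constant on each $F$-component. By (a), it takes different values on
different $F$-components. For $a\in\fc$, we define $l_b(a)$ to be the
eigenspace in $V(\la)$ with eigenvalue $\theta_b(0,a)$. Properties (i) and
(ii) now follow from Lemma~\ref{lem:cont}.

Two such labellings differ by a permutation of $B(\la)$ which preserves
weights and permutes the $F$-components for every $F$. By the remark after
Theorem~\ref{th:crystal}, this permutation is an automorphism of the crystal.
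It is the identity, because $B(\la)$ is connected and has a unique highest
weight vector.
\end{proof}

\begin{example}
Let $n=2$ and $\la=(2)$. The cell $Y^\la$ consists of the spaces spanned by
$z+s$ and $z^4-2sz^3+s'$. Such a space has Wronskian $z^4-2s^2z^2-s'/3$. So
the two elements $1\otimes2$ and $2\otimes1$ of weight $(1,1)$ correspond to
the two solutions of
$$2s^2=a_1^2+a_2^2 .$$
The solutions remain distinct on the wall $a_1=a_2>0$, since the two words lie
in different $1$-strings. They merge only at $a=0$, where the odd operator
joins the two strings.
\end{example}

\end{document}
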